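\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The Ramsey numbers $R(3,\ldots,3,k)$]{The Ramsey numbers $R(3,\ldots,3,k)$\\ up to a factor of two per colour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andrades, Campos and Morris recently found the order of magnitude of the $r$-colour Ramsey number $R_r(3,\ldots,3,k)$ for fixed $r$. We sharpen their theorem to
$$\bigg(\frac{1}{2^{r-1}}+o(1)\bigg)\frac{k^r}{(\log k)^{r-1}} \le R_r(3,\ldots,3,k) \le \big(1+o(1)\big)\frac{k^r}{(\log k)^{r-1}},$$
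which extends the best known asymptotic bounds on $R(3,k)$ to any number of colours. We also show that $R_r(3,\ldots,3,k) = k\cdot\Theta(k/\log k)^{r-1}$, with absolute implied constants, whenever $2 \le r \le k^{1/5}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R_r(3,\ldots,3,k)$ denote the least $n$ for which each colouring of $E(K_n)$ with $r$ colours has a triangle in one of the colours $1,\ldots,r-1$, or a $K_k$ in colour $r$. With two colours this is the classical number $R(3,k)$, whose order of magnitude was found by Ajtai, Koml\'os and Szemer\'edi~\cite{AKSz} and Kim~\cite{Kim}. Its leading constant is now known to within a factor of two:
\begin{equation}\label{eq:R3k}
\bigg(\frac12+o(1)\bigg)\frac{k^2}{\log k} \le R(3,k) \le \big(1+o(1)\big)\frac{k^2}{\log k}.
\end{equation}
Here the upper bound is due to Shearer~\cite{Sh83}, and the lower bound to Hefty, Horn, King and Pfender~\cite{HHKP}. All logarithms in this paper are natural.

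For $r \ge 3$ the correct power of $k$ was found by Alon and R\"odl~\cite{AR}. The remaining polylogarithmic gap was closed by Andrades, Campos and Morris~\cite[Theorem~2.1]{ACM}, who showed that there is a constant $C$ with
\begin{equation}\label{eq:ACM}
\frac{k^r}{(C\log k)^{r-1}} \le R_r(3,\ldots,3,k) \le \frac{(Crk)^r}{(\log k)^{r-1}}
\end{equation}
for all $r \ge 2$ and $k \ge C^3$. Wang~\cite{Wang} has since found the order of magnitude for every fixed mixture of triangles and copies of $K_4$. These results leave the leading constant unspecified, and the two sides of~\eqref{eq:ACM} differ by a factor of more than $r^r$.

We improve both sides of~\eqref{eq:ACM}. With three colours our bounds differ by a factor of four.

\begin{theorem}\label{thm:three}
As $k \to \infty$,
$$\bigg(\frac14+o(1)\bigg)\frac{k^3}{(\log k)^2} \le R(3,3,k) \le \big(1+o(1)\big)\frac{k^3}{(\log k)^2}.$$
\end{theorem}

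In general we lose only the factor of two from~\eqref{eq:R3k}, once for each triangle.

\begin{theorem}\label{thm:fixed}
If $r \ge 2$ is fixed and $k \to \infty$, then
$$\bigg(\frac{1}{2^{r-1}}+o(1)\bigg)\frac{k^r}{(\log k)^{r-1}} \le R_r(3,\ldots,3,k) \le \big(1+o(1)\big)\frac{k^r}{(\log k)^{r-1}}.$$
\end{theorem}

A different argument removes the factor $r^r$ from~\eqref{eq:ACM} even when $r$ is a power of $k$.

\begin{theorem}\label{thm:growing}
There is an absolute constant $C$ such that
$$R_r(3,\ldots,3,k) \le k\bigg(\frac{Ck}{\log k}\bigg)^{r-1}$$
for all sufficiently large $k$ and all $2 \le r \le k^{1/5}$.
\end{theorem}

By the lower bound in~\eqref{eq:ACM}, this is best possible up to the value of $C$. Previously the gap was about $\min\{r,\log k\}$ per colour, the second term coming from the elementary bound $(k+r)^r$. We have not tried to optimise the exponent $1/5$.

We do not determine the leading constant in Theorem~\ref{thm:fixed}. We expect the lower bound to be sharp, as Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS25} conjectured for $r=2$.

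The theorems above follow from three statements about graphs. To motivate the first, consider the union of the triangle-free colours in an extremal colouring. Its degree $d$ is roughly $k^{r-1}$, and one can show that it has at most roughly $d^2n/k$ triangles. The classical estimate for such graphs, used in~\cite{AR,ACM}, beats the bound $n/d$ on the independence number only by a factor of order $\log k$, whereas Shearer's theorem for triangle-free graphs gains $\log d \sim (r-1)\log k$. We recover all of Shearer's bound when the clique number is bounded.

\begin{theorem}\label{thm:few}
For every $\ell \ge 3$ and $\eps > 0$ there is a constant $C$ such that the following holds for all large $d$. If $G$ is a $K_\ell$-free graph with $n$ vertices, $\Delta(G) \le d$ and at most $d^2n/(\log d)^C$ triangles, then
$$\alpha(G) \ge (1-\eps)\frac{n\log d}{d}.$$
\end{theorem}

Without the condition on triangles, the bound $\Omega_\ell(n\log d/d)$ was proved by OpenAI~\cite{OAI}. The constant $1$ was known for graphs in which all codegrees are small~\cite{CJMS23}, and for $K_{t,t,t}$-free graphs~\cite{DJM}. The closest result is that of Ma and Yang~\cite[Theorem~4.1]{MY}, who obtained it for $K_\ell$-free graphs with $\alpha(G) \le k$ and $d = \Theta\big(k^{\ell-2}/(\log k)^{\ell-3}\big)$. That relation between degree and clique number fails in our setting: already for $R(3,3,k)$ the degree is roughly $k^2$, while the graph may contain $K_5$. If Theorem~\ref{thm:few} were true with $2-\eps$ in place of $1-\eps$, then the lower bound in Theorem~\ref{thm:fixed} would be sharp for every $r$.

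The second statement is the one behind Theorem~\ref{thm:growing}. We write $N_i(v)$ for the neighbourhood of $v$ in $G_i$, or in colour $i$.

\begin{theorem}\label{thm:many}
Let $k$ be sufficiently large, let $1 \le s \le k^{1/5}$, and put $p = 10^{-4}(\log k)/k$ and $n = \lceil kp^{-s}\rceil$. Suppose that $G_1,\ldots,G_s$ are triangle-free graphs on the same $n$ vertices, and that
\begin{equation}\label{eq:rainbow}
\bigg|\bigcap_{i \in S} N_i(v_i)\bigg| \le p^{|S|}n
\end{equation}
for every $S \subset [s]$ and all vertices $(v_i)_{i \in S}$. Then $\alpha(G_1 \cup \cdots \cup G_s) \ge k$.
\end{theorem}

For the lower bound we follow~\cite{ACM} in applying the method of Alon and R\"odl to the construction of~\cite{HHKP}. Rather than just counting independent sets, we need a stability theorem, which says that almost all of them lie almost inside one of polynomially many small sets. A sequence of vertices is \emph{independent} if no two of its terms are adjacent.

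\begin{theorem}\label{thm:graph}
Fix $\eps,\gamma \in (0,1/2)$, let $k$ be sufficiently large, and put $p = (2+3\eps)(\log k)/k$. There is a triangle-free graph $\Gamma$, and a family $\cC$ of at most $k^4$ subsets of $V(\Gamma)$ of size at most $p\,v(\Gamma)$, with the following properties. Call $x \in V(\Gamma)^k$ \emph{scattered} if each member of $\cC$ contains fewer than $(1-\eps)k$ of its terms. Then a uniformly random $x$ satisfies
$$\Pr(x \text{ is independent}) \le k^{-(1-3\gamma)k}$$
and
$$\Pr(x \text{ is independent and scattered}) \le k^{-(1+\eps^3/4-3\gamma)k}.$$
\end{theorem}

Section~\ref{sec:deduce} derives the Ramsey bounds from these three statements. Theorems~\ref{thm:few} and~\ref{thm:many} are proved in Sections~\ref{sec:few} and~\ref{sec:many}. We define $\Gamma$ in Section~\ref{sec:construction}, study its closed pairs in Section~\ref{sec:closed}, and prove Theorem~\ref{thm:graph} in Section~\ref{sec:final}.

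\section{Deducing the Ramsey bounds from Theorems~\ref{thm:few}--\ref{thm:graph}}\label{sec:deduce}

Write $R_r = R_r(3,\ldots,3,k)$, with $R_1 = k$, and put $s = r-1$. Call a colouring \emph{valid} if it has none of the forbidden monochromatic cliques. Theorem~\ref{thm:three} is a special case of Theorem~\ref{thm:fixed}, so only the other two Ramsey theorems need proofs.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:fixed}]
Fix $0 < \eps < 1/(2s)$, take $\Gamma$, $\cC$ and $p$ from Theorem~\ref{thm:graph} with $\gamma = \eps^3/(24s)$, and let $n = \lfloor (1-2s\eps)kp^{-s}\rfloor$. Choose maps $\pi_1,\ldots,\pi_s \colon [n] \to V(\Gamma)$ independently and uniformly at random. Give $uv$ the least colour $i$ such that $\pi_i(u)\pi_i(v) \in E(\Gamma)$, or colour $r$ if there is none. The first $s$ colours are triangle-free, and every $\pi_i$ maps a $K_k$ of colour $r$ to an independent sequence.

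Since $\binom nk \le k^{sk}$, the expected number of such cliques with a scattered image is at most
$$s\binom nk k^{-(s+\eps^3/4-3s\gamma)k} \le sk^{-\eps^3k/8} = o(1).$$
A $k$-set with no scattered image has at least $(1-s\eps)k$ vertices in $\bigcap_{i}\pi_i^{-1}(C_i)$ for some $C_1,\ldots,C_s \in \cC$. There are at most $k^{4s}$ such intersections, and the size of each is binomial with mean at most $(1-2s\eps)k$. By Chernoff's inequality, with high probability none of them is that large. Hence $R_r > n$, and we let $\eps \to 0$.
\end{proof}

Both upper bounds start, as in~\cite{AR,ACM}, from the fact that $N_i(v)$ spans no edge of colour $i$ if $i \le s$. In a valid colouring we therefore have
\begin{equation}\label{eq:induct}
\bigg|\bigcap_{i \in S}N_i(v_i)\bigg| < R_{r-|S|}
\end{equation}
for all $S \subset [s]$ and all vertices $(v_i)_{i \in S}$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:fixed}]
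We show by induction on $r$ that
\begin{equation}\label{eq:recursion}
R_r \le \big(1+o(1)\big)\frac{k}{\log k}\cdot R_{r-1}.
\end{equation}
By induction and the lower bound, $R_j = \Theta\big(k^j/(\log k)^{j-1}\big)$ for $j < r$. Take a valid colouring of $K_n$, and let $G$ be the union of the first $s$ colours. By Ramsey's theorem $G$ is $K_\ell$-free for some $\ell = \ell(r)$, and by~\eqref{eq:induct} its degrees are at most $d = sR_{r-1}$.

If $r = 2$ then $G$ has no triangles. Otherwise, each triangle has a vertex at which two different colours meet, so by~\eqref{eq:induct} there are at most $e(G)s^2R_{r-2} = O\big(d^2n(\log k)/k\big)$ triangles. As $\log d \sim s\log k$, Theorem~\ref{thm:few} applies for every fixed $\eps$, and gives
$$k > \alpha(G) \ge \big(1-o(1)\big)\frac{n \cdot s\log k}{sR_{r-1}}.$$
This proves~\eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
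With $p$ as in Theorem~\ref{thm:many}, we show by induction on $s$ that every valid $(s+1)$-colouring has fewer than $kp^{-s}$ vertices. This is clear if $s = 0$. If it first fails at some $s \le k^{1/5}$, take a valid colouring with exactly $\lceil kp^{-s}\rceil$ vertices. Then~\eqref{eq:induct} and the induction hypothesis imply~\eqref{eq:rainbow}, so Theorem~\ref{thm:many} yields a $K_k$ in the last colour, a contradiction.
\end{proof}

\section{Independent sets in graphs with few triangles}\label{sec:few}

We will prove Theorem~\ref{thm:few} by choosing vertices one at a time, so that deleting each closed neighbourhood lowers a certain potential by at most $1+o(1)$. The potential is a maximum over vertex weights, as in the work of Davies~\cite{Dav} and OpenAI~\cite{OAI}, and its vertex term has the shape that Ma and Yang~\cite{MY} use with constant weights. It also includes a penalty for triangles, whose coefficient we slowly reduce as the process runs.

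Fix $\ell \ge 3$ and $0 < \eps < 1/5$. It is enough to obtain the constant $1-5\eps$. Replacing $G$ by a disjoint union of copies of itself, we may assume that $n \ge d^3$. Set
$$L = \log d, \qquad \nu = \frac{nL}{d}, \qquad b = \frac{400\ell}{\eps^2} \qquad\text{and}\qquad C = 2e^{2b}+1,$$
and define $f(0) = 0$ and $f(x) = 2x\big(\sqrt{\log(1/x)} - \eps\sqrt L\big)$ for $0 < x \le 1$.

Given $U \subset V(G)$ and $w \in [0,1]^U$, write $w(X) = \sum_{v \in X}w_v$. The \emph{weight} of an edge or triangle of $G[U]$ is the product of the weights of its vertices. We write $w_e$ for the weight of an edge $e$, and $E(w)$ and $T(w)$ for the total weights of the edges and of the triangles. Define
$$Q_K(w) = \sum_{v \in U}f(w_v) - 2E(w) - KT(w) \qquad\text{and}\qquad \Psi_K(U) = \max_{w \in [0,1]^U}Q_K(w).$$

\begin{lemma}\label{lem:step}
Suppose that $L^2 \le K \le L^C$ and $\Psi_K(U) \ge \eps\nu$, and let $K' = K^{1-b/\nu}$. Then some $z \in U$ satisfies
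$$\Psi_{K'}\big(U \setminus N[z]\big) \ge \Psi_K(U) - 1 - \eps.$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:few}, assuming Lemma~\ref{lem:step}]
Start with $K = L^{C-1}$. The constant weight $\sqrt L/d$ has $\sum_v f(w_v) = (2-2\eps-o(1))\nu$, $2E(w) \le \nu$ and $KT(w) \le \nu/\sqrt L$. Hence $\Psi_K(V(G)) \ge (1-3\eps)\nu$. Now apply the lemma repeatedly. After $j \le \nu$ steps the coefficient $K$ is still at least $L^2$, since $(1-b/\nu)^j \ge e^{-2b}$. We can therefore make at least $(1-4\eps)\nu/(1+\eps) \ge (1-5\eps)\nu$ steps, and the chosen vertices form an independent set.
\end{proof}

\subsection{The optimal weights}

Fix $K$ and $U$ as in Lemma~\ref{lem:step}, and let $w$ maximise $Q_K$. In the rest of this section neighbourhoods are taken in $G[U]$. We have $w_v \le d^{-\eps^2}$ for all $v$, since $f$ is negative at larger values. We also have $w_v > 0$, since $f(x)/x \to \infty$ as $x \to 0$. Put
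$$h_v = \log(1/w_v), \qquad s_v = w\big(N(v)\big) \qquad\text{and}\qquad c_{uv} = w\big(N(u) \cap N(v)\big),$$
and let $t_v$ be the total weight of the edges inside $N(v)$. Differentiating $Q_K$ in $w_v$ gives
\begin{equation}\label{eq:stationary}
f(w_v) = w_v\big(h_v^{-1/2} + 2s_v + Kt_v\big),
\end{equation}
and in particular
\begin{equation}\label{eq:degree}
s_v \le \sqrt{h_v} - \eps\sqrt L.
\end{equation}
Call $v$ \emph{negligible} if $w_v < d^{-9}$. Every other vertex has $s_v \le 3\sqrt L$. Considering the cases $x \ge d^{-9}$ and $x < d^{-9}$ separately, we see that
\begin{equation}\label{eq:fbound}
f(x) \le 6x\sqrt L + 1/d.
\end{equation}
The total weight $W = w(U)$ thus satisfies $\eps\nu \le 6W\sqrt L + n/d$, and so
\begin{equation}\label{eq:W}
W \ge \frac{\eps\nu}{7\sqrt L} \ge \frac nd \ge d^2.
\end{equation}

\subsection{Edges with heavy common neighbourhoods}

Deleting a neighbourhood does most harm when it removes two vertices of the same triangle, so we must control the edges $uv$ for which $c_{uv}$ exceeds
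$$c_0 = \frac{6\ell\log K}{\eps\sqrt L}.$$
This is the only place where we use that $G$ is $K_\ell$-free. We move weight onto a sparse set, adapting the exchange argument in~\cite[Section~2]{OAI}; the way we find that set goes back to Ajtai, Erd\H{o}s, Koml\'os and Szemer\'edi~\cite{AEKS}.

\begin{lemma}\label{lem:twins}
Let $v \in U$ be non-negligible, and let $X$ be the set of non-negligible $u \in N(v)$ with $c_{uv} > c_0$. Then $w(X) \le K^{-2}$.
\end{lemma}

\begin{proof}
Suppose not. Start with $Y = X$, and as long as some $u \in Y$ has $w(N(u) \cap Y) > K^{-5}w(Y)$, replace $Y$ by $N(u) \cap Y$. The vertices used form a clique with $v$, so there are at most $\ell-2$ replacements. The final set satisfies $K^{8-5\ell} \le w(Y) \le 3\sqrt L$, and so $M = K/w(Y)$ lies between $1$ and $K^{5\ell}$. Note that $Mw_u \le 1$ for all $u$.

We change $w$ in two stages. First set the weights on $N(v)$ to zero. By~\eqref{eq:fbound}, this reduces $Q_K$ by at most $18L+1$. Then give each $u \in Y$ the weight $Mw_u$. Since $h_u \ge \eps^2L$,
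$$f(Mw_u) \ge Mf(w_u) - \frac{2Mw_u\log M}{\sqrt{h_u}} \ge Mw_u\bigg(2s_u + Kt_u - \frac{5c_0}{3}\bigg),$$
by~\eqref{eq:stationary}. The edges and triangles whose only vertex in $Y$ is $u$ cost at most $Mw_u\big(2(s_u - c_0) + Kt_u\big)$, because the neighbours of $u$ outside $N(v)$ have weight $s_u - c_{uv}$. Summing over $u \in Y$, we have so far gained at least $Kc_0/3$ in the second stage.

It remains to pay for the edges and triangles with at least two vertices in $Y$. By the choice of $Y$, the edges inside it have new weight at most $K^{-5}(Mw(Y))^2 = K^{-3}$ in total. The common neighbourhood of each has new weight at most $3\sqrt L + K \le 2K$. The cost is therefore at most $K^{-3}(2+2K^2) \le 1$.

Altogether $Q_K$ has increased by at least $Kc_0/3 - 18L - 2$. This is positive, since $K \ge L^2$ and $c_0 \ge L^{-1/2}$, which contradicts the choice of $w$.
\end{proof}

\subsection{Deleting a random neighbourhood}

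\begin{proof}[Proof of Lemma~\ref{lem:step}]
Choose $z \in U$ with probability $w_z/W$, and let $w'$ be the restriction of $w$ to $U \setminus N[z]$. Sum~\eqref{eq:stationary} over $N[z]$. An edge or triangle with $j \ge 1$ vertices in $N[z]$ is counted $j$ times in this sum, but is removed only once. As $j-1 \le \binom j2$, it follows that
$$Q_K(w) - Q_K(w') \le \sum_{u \in N[z]}\frac{w_u}{\sqrt{h_u}} + \sum_{e \subset N[z]}w_e(2+Kc_e),$$
where $e$ ranges over edges. Taking expectations gives
\begin{equation}\label{eq:loss}
W\cdot\Ex\big[Q_K(w) - Q_K(w')\big] \le \sum_{u}\frac{w_u(s_u+w_u)}{\sqrt{h_u}} + \sum_{e = uv}w_e(2+Kc_e)(c_e+w_u+w_v).
\end{equation}
The first sum is at most $W$, by~\eqref{eq:degree}. Since $\sum_e w_ec_e = 3T(w)$, the second is at most
$$2\sum_u w_u^2s_u + 6\big(1+Kd^{-\eps^2}\big)T(w) + K\sum_e w_ec_e^2.$$
Here the first term is $o(W)$, as $w_us_u \le w_u\sqrt{h_u} \le \sqrt{w_u} = o(1)$, and the second is at most $c_0KT(w)$. In the third, the edges with $c_e \le c_0$ contribute at most $3c_0KT(w)$, and those with a negligible endpoint at most $Knd^{-6} = o(W)$. By Lemma~\ref{lem:twins}, the other edges contribute at most $K \cdot WK^{-2} \cdot 9L = o(W)$. Thus~\eqref{eq:loss} gives
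$$\Ex\big[Q_K(w) - Q_K(w')\big] \le 1 + \eps + \frac{4c_0K}{W}\cdot T(w).$$

Reducing $K$ pays for the last term. Indeed, by~\eqref{eq:W}, a given triangle meets $N[z]$ with probability at most $3(d+1)/W \le 1/2$, and so $\Ex[T(w')] \ge T(w)/2$. Using~\eqref{eq:W} again,
$$K - K' \ge \frac{0.9\,bK\log K}{\nu} \ge \frac{8c_0K}{W}.$$
Since $Q_{K'}(w') = Q_K(w') + (K-K')T(w')$, we obtain $\Ex[Q_{K'}(w')] \ge Q_K(w) - 1 - \eps$.
\end{proof}

\section{A random greedy process for many colours}\label{sec:many}

We now prove Theorem~\ref{thm:many}. We repeatedly choose a vertex according to a weight function, give its neighbours weight zero, and raise the other weights so that their expectations are preserved. This device is familiar from the work of Johansson~\cite{Joh} and Martinsson~\cite{Mar}. The difficulty here is that weighted degrees are not concentrated, and discarding the vertices whose degree becomes large could cost a constant proportion of the weight for each colour. We therefore give each vertex an extra factor $\psi_i$ for each colour, which falls as its degree in that colour rises. A vertex then has almost no weight left by the time it must be discarded.

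\subsection{The process}

Let $V$ be the vertex set, and write $\langle\phi\rangle = \frac1n\sum_{v \in V}\phi(v)$. A \emph{state} consists of functions $\beta_i,\psi_i \colon V \to [0,\infty)$ for $i \in [s]$, all of which are initially equal to $1$. Put
$$g_i = \beta_i\psi_i, \qquad g = \prod_{i}g_i, \qquad g_{-i} = \prod_{j \ne i}g_j \qquad\text{and}\qquad D_i(v) = \frac1p\big\langle\beta_i\,g_{-i}\,\one_{N_i(v)}\big\rangle.$$
A vertex $v$ is \emph{$i$-active} if $\beta_i(v) > 0$ and $\psi_i(v) \ge k^{-1/2}$. Let $\mu$ be the probability measure proportional to $g$ on the set of vertices that are $i$-active for every $i$.

In one step we choose $z$ according to $\mu$, and for each $i$ and each $i$-active $v$ we set
$$\beta_i'(v) = \beta_i(v)\cdot\frac{\one[z \notin N_i(v)]}{1-\mu(N_i(v))} \qquad\text{and}\qquad \psi_i'(v) = \psi_i(v) - \xi_i(v),$$
where primes denote the new state, and
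$$\xi_i(v) = \frac1p\big\langle(\beta_i'-\beta_i)\,g_{-i}\,\one_{N_i(v)}\big\rangle.$$
If $v$ is not $i$-active, then $\beta_i(v)$ and $\psi_i(v)$ do not change. After $z$ is chosen no vertex of $N_i(z)$ is ever $i$-active again, so the chosen vertices form an independent set in $G_1 \cup \cdots \cup G_s$.

Let $\cT_i$ consist of the constant function $1$ and the functions $\one_{N_i(v)}/p$ for $v \in V$.

\begin{definition}
A state is \emph{good} if the following hold.
\begin{itemize}
\item[$(a)$] $\langle\phi_1\cdots\phi_s\rangle \le 2$ whenever $\phi_i \in \cT_i \cup \{g_i\}$ for each $i$.
\item[$(b)$] $\langle g\rangle \ge 2/3$.
\item[$(c)$] $\psi_i(v) + D_i(v) \le 3$ for each $i$ and each $i$-active $v$.
\end{itemize}
\end{definition}

By~\eqref{eq:rainbow}, these quantities are initially at most $1$, equal to $1$, and at most $2$, respectively. We run the process for $2k$ steps, stopping early if we reach a state that is not good. Set
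$$M = k^{1/200} \qquad\text{and}\qquad \theta = 126Mp \le k^{-0.99}.$$

\begin{lemma}\label{lem:basic}
Each step is well defined, and $\beta_i \le M$ throughout. In each good state we have $g_i \le 3\beta_i$ and $\mu \le 2g/n$, and $\mu(N_i(v)) \le 18p$ for every $i$-active $v$.
\end{lemma}

\begin{proof}
We use induction on time. Consider a good state with $\beta_i \le M$ for all $i$. If $v$ is $i$-active then $\psi_i(v) \le 3$ by~$(c)$, and otherwise $g_i(v) \le k^{-1/2}\beta_i(v)$. By~$(a)$, the vertices that are inactive in some colour thus contribute at most $2sMk^{-1/2} = o(1)$ to $\langle g\rangle$. Hence $\mu \le 2g/n$ by~$(b)$, and $\mu(N_i(v)) \le 6pD_i(v) \le 18p$ if $v$ is $i$-active.

It follows that
\begin{equation}\label{eq:beta}
-\beta_i\one_{N_i(z)} \le \beta_i' - \beta_i \le 20p\,\beta_i,
\end{equation}
so $\beta_i$ never exceeds $e^{40pk} \le M$. For $i$-active $v$, it also follows that
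\begin{equation}\label{eq:xi}
-\kappa_i(v,z) \le \xi_i(v) \le 60p, \qquad\text{where}\quad \kappa_i(v,z) = \frac1p\big\langle\beta_i\,g_{-i}\,\one_{N_i(v) \cap N_i(z)}\big\rangle.
\end{equation}
As $60p < k^{-1/2}$, the function $\psi_i'$ is non-negative.
\end{proof}

\subsection{The effect of one step}

In the next two lemmas we consider a step taken from a good state, and expectations are over the choice of $z$. Define the symmetric function
$$Y_i(v,z) = M\big(3\cdot\one[vz \in E(G_i)] + \kappa_i(v,z) + 120p\big).$$

\begin{lemma}\label{lem:local}
If $v$ is $i$-active, then the following hold.
\begin{itemize}
\item[(i)] Both $|\beta_i'(v)-\beta_i(v)|$ and $|g_i'(v)-g_i(v)|$ are at most $Y_i(v,z)$.
\item[(ii)] $Y_i(v,\cdot)$ is a non-negative combination of members of $\cT_i$ whose coefficients have sum at most $\theta$.
\item[(iii)] $\big|\Ex[g_i'(v)-g_i(v)]\big| \le \theta^2$.
\end{itemize}
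Moreover, if $J \subset [s]$ and $v$ is $j$-active for all $j \in J$, then
\begin{equation}\label{eq:product}
\Ex\bigg[\prod_{j \in J}Y_j(v,z)\bigg] \le 4(3M\theta)^{|J|}.
\end{equation}
\end{lemma}

\begin{proof}
At $v$ we have $g_i'-g_i = (\beta_i'-\beta_i)\psi_i - \beta_i'\xi_i$, so (i) follows from~\eqref{eq:beta} and~\eqref{eq:xi}. For (ii), write
$$\kappa_i(v,\cdot) = \sum_{u \in N_i(v)}\frac{\beta_i(u)g_{-i}(u)}{n}\cdot\frac{\one_{N_i(u)}}{p}.$$
These coefficients have sum $pD_i(v) \le 3p$, so those of $Y_i(v,\cdot)$ have sum at most $126Mp$.

For (iii), note that $\Ex[\beta_i'] = \beta_i$, and hence $\Ex[\xi_i(v)] = 0$. Therefore
$$\Ex\big[g_i'(v)-g_i(v)\big] = -\Ex\big[\beta_i'(v)\xi_i(v)\big] = \frac{\beta_i(v)}{1-\mu(N_i(v))}\cdot\Ex\big[\xi_i(v)\one[z \in N_i(v)]\big].$$
If $z \in N_i(v)$ then $\kappa_i(v,z) = 0$, because $G_i$ is triangle-free. By~\eqref{eq:xi}, the right-hand side thus lies between $0$ and $2M\cdot 60p\cdot 18p \le \theta^2$.

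Finally, $\mu \le \frac2n(3M)^{|J|}\prod_{j \notin J}g_j$ by Lemma~\ref{lem:basic}. Expanding each $Y_j(v,\cdot)$ using (ii), and applying~$(a)$ to each term, gives~\eqref{eq:product}.
\end{proof}

\begin{lemma}\label{lem:global}
Each of the quantities in $(a)$, $(b)$ and $(c)$ changes by at most $k^{-3/4}$, and its expected change is at most $k^{-3/2}$ in absolute value.
\end{lemma}

\begin{proof}
First let $X = \langle\phi_1\cdots\phi_s\rangle$ be as in~$(a)$, which includes the case $X = \langle g\rangle$. Then
$$X'-X = \sum_{\emptyset \ne J \subset [s]}X_J, \qquad\text{where}\quad X_J = \bigg\langle\prod_{j \in J}(\phi_j'-\phi_j)\prod_{j \notin J}\phi_j\bigg\rangle.$$
The function $\phi_j'-\phi_j$ vanishes at the vertices that are not $j$-active, and is at most $Y_j(z,\cdot)$ in absolute value. Since $z$ is active in every colour, Lemma~\ref{lem:local}(ii) and~$(a)$ give the first of the bounds
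\begin{equation}\label{eq:XJ}
|X_J| \le 2\theta^{|J|}, \qquad \Ex|X_J| \le 8(3M\theta)^{|J|} \qquad\text{and}\qquad \big|\Ex[X_{\{j\}}]\big| \le 2\theta^2.
\end{equation}
The other two follow from~\eqref{eq:product} and Lemma~\ref{lem:local}(iii), since $\big\langle\prod_{j \notin J}\phi_j\big\rangle \le 2$ by~$(a)$.

Now expand $X = D_i(v)$ in the same way, with $\phi_i = \beta_i\one_{N_i(v)}/p$ and $\phi_j = g_j$ for $j \ne i$. The term $X_{\{i\}}$ equals $\xi_i(v)$, and so is cancelled by the change in $\psi_i(v)$. Both $\phi_i$ and $|\phi_i'-\phi_i|$ are at most $M\one_{N_i(v)}/p$, and the latter is also at most $Y_i(z,\cdot)\one_{N_i(v)}/p$. As $\one_{N_i(v)}/p \in \cT_i$, the same argument shows that $|X_J| \le 2M\theta^{|J \setminus \{i\}|}$, and that the other two bounds in~\eqref{eq:XJ} hold, for $j \ne i$, with an extra factor of $M$.

In either case, summing over $J$ shows that the change is at most $4M\big((1+\theta)^s-1\big) = O(Ms\theta)$, and that the expected change is at most
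$$2Ms\theta^2 + 8M\sum_{j \ge 2}\binom sj(3M\theta)^j = O\big(M^3s^2\theta^2\big).$$
Since $Ms\theta \le k^{-0.78}$ and $M^3s^2\theta^2 \le k^{-1.56}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Follow each quantity in $(a)$--$(c)$ until the process stops, freezing $\psi_i(v)+D_i(v)$ once $v$ is no longer $i$-active. By Lemma~\ref{lem:global} and the Azuma--Hoeffding inequality, a given quantity ends more than $1/4$ away from its initial value with probability $\exp(-\Omega(k^{1/2}))$. There are at most $(n+2)^s + sn = \exp\big(O(k^{2/5}\log k)\big)$ quantities. So with high probability the final state is good, and the process runs for all $2k$ steps.

By Lemma~\ref{lem:basic} we have $\mu \le 2(3M)^s/n \le 2(3Mp)^s/k = o(1/k)$ at every step. The expected number of steps that repeat an earlier vertex is therefore $o(k)$, and with high probability at least $k$ distinct vertices are chosen.
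\end{proof}

\section{The construction}\label{sec:construction}

It remains to prove Theorem~\ref{thm:graph}. Fix $\eps,\gamma \in (0,1/2)$, on which implied constants may depend, and set
$$q = \frac{(1+\eps)\log k}{k}, \qquad m = \lceil k^{2-\gamma}\rceil \qquad\text{and}\qquad t = \lceil\log k\rceil.$$
Sample $A$ and $B$ independently from $G(m,q)$. The graph $\Gamma$ has vertex set $[m]^2$. A pair of vertices $(a,b)$, $(a',b')$ is \emph{closed} if $N_A(a) \cap N_A(a')$ or $N_B(b) \cap N_B(b')$ is non-empty. The pair is an edge of $\Gamma$ if it is not closed, and either $aa' \in E(A)$ or $bb' \in E(B)$. This is the construction of~\cite{HHKP}, with the deletion rule used in~\cite{ACM}.

Two edges of a triangle would come from the same graph, $A$ or $B$, and would close the third. So $\Gamma$ is triangle-free. The family $\cC$ consists of the $m^2 \le k^4$ sets
$$\big(N_A(a) \times [m]\big) \cup \big([m] \times N_B(b)\big), \qquad a,b \in [m].$$

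\begin{definition}
A graph on $[m]$ is \emph{typical} if the following hold.
\begin{itemize}
\item[$(a)$] Its maximum degree is at most $(1+\eps/3)qm$.
\item[$(b)$] Any two distinct vertices have at most $t$ common neighbours.
\item[$(c)$] It does not contain the $1$-subdivision of any graph with at most $t$ vertices and at least $5t/\gamma$ edges.
\end{itemize}
\end{definition}

Deleting edges preserves typicality. If $A$ and $B$ are typical, then each member of $\cC$ has size at most $2(1+\eps/3)qm^2 \le p\,v(\Gamma)$, with $p$ as in Theorem~\ref{thm:graph}.

\begin{lemma}\label{lem:typical}
With high probability $A$ and $B$ are typical.
\end{lemma}

\begin{proof}
Property $(a)$ follows from Chernoff's inequality, as $qm \ge k^{1/2}$. Since $t^2q^2m \le k^{-\gamma/2}$, property $(b)$ fails with probability at most $m^2(q^2m)^t = o(1)$, and property $(c)$ with probability at most $m^t(t^2q^2m)^{5t/\gamma} \le k^{-t/2}$.
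\end{proof}

\section{Bounding the number of closed pairs}\label{sec:closed}

Throughout this section we fix a sequence $x \in V(\Gamma)^k$, with terms $x_i = (a_i,b_i)$. All of our estimates are uniform in $x$. Say that $a_i$ is \emph{new} if it differs from $a_1,\ldots,a_{i-1}$, and \emph{popular} if its value occurs more than $k/t^7$ times among $a_1,\ldots,a_k$. We use the same words for $b_i$.

Let $I_2$ be the set of $i \in [k]$ such that $a_i$ or $b_i$ is popular, or neither of them is new. Divide $J = [k] \setminus I_2$ into three sets: $I_0$, where both coordinates are new; $I_A$, where only $a_i$ is new; and $I_B$, where only $b_i$ is new. This partition does not depend on $A$ or $B$.

As in~\cite{HHKP}, we treat large and small neighbourhoods separately. For $z \in [m]$, let
$$J_A(z) = \{i \in J : a_i \in N_A(z)\},$$
and call $z$ an \emph{$A$-hub} if $|J_A(z)| > k/t^2$. Define $J_B(z)$ and $B$-hubs likewise.

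\begin{lemma}\label{lem:hubs}
If $A$ is typical, then there are fewer than $2t^2$ $A$-hubs. The sets $J_A(z)$, where $z$ ranges over these hubs, together contain $o(k)$ indices $i$ for which $a_i$ is new, and only $o(k)$ indices lie in two of them. The same holds for $B$.
\end{lemma}

\begin{proof}
No index in $J$ has a popular coordinate, so $|J_A(z) \cap J_A(z')| \le k/t^6$ for $z \ne z'$. Any $2t^2$ hubs would thus cover more than $2k - 2k/t^2 > k$ indices, which is impossible. It follows that at most $2k/t^2$ indices lie in two of the sets, and that the sets contain at most $2t^2\Delta(A) = o(k)$ indices with $a_i$ new.
\end{proof}

A pair $\{i,j\} \subset J$ is \emph{lightly closed} if it lies in $J_A(z)$ for some $z$ that is not an $A$-hub, or in $J_B(z)$ for some $z$ that is not a $B$-hub. We call $z$ a \emph{witness} for the pair.

\begin{lemma}\label{lem:light}
If $A$ and $B$ are typical, then $O(k^2/t)$ pairs are lightly closed.
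\end{lemma}

\begin{proof}
By symmetry we need only count pairs with a witness in $A$. At most $k^2/t^7$ of them have $a_i = a_j$. Let $P$ be the set of the others, and fix a witness for each.

Choose $i_1,\ldots,i_t \in [k]$ independently and uniformly. Call $\{l,l'\} \subset [t]$ \emph{isolated} if $\{i_l,i_{l'}\} \in P$, and its witness $z$ is such that none of the other $t-2$ samples lies in $J_A(z)$. As $z$ is not a hub, this has probability at least $(2|P|/k^2)(1-1/t)$.

Isolated pairs have distinct witnesses, and the vertices $a_{i_l}$, for those $l$ that belong to an isolated pair, are distinct. After discarding the at most $t$ isolated pairs whose witness is one of $a_{i_1},\ldots,a_{i_t}$, we obtain a $1$-subdivision in $A$. So there are never more than $5t/\gamma + t$ isolated pairs, and taking expectations gives $|P| = O(k^2/t)$.
\end{proof}

An \emph{$A$-slot} is a pair $\{i,j\} \subset I_0 \cup I_A$; it is \emph{filled} if $a_ia_j \in E(A)$. Similarly, a \emph{$B$-slot} is a pair $\{i,j\} \subset I_0 \cup I_B$, and is filled if $b_ib_j \in E(B)$. A pair in $I_0$ gives one slot of each kind. Different slots correspond to different potential edges, so they are filled independently with probability $q$.

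Being filled and being lightly closed are not independent. To separate them we pass to a random set of slots, in the spirit of~\cite[Lemma~5.1]{ACM}. Put $\lambda = k\log k/\sqrt{\log\log k}$.

\begin{lemma}\label{lem:filled}
The probability that $A$ and $B$ are typical, and that at least $\lambda$ slots are both filled and lightly closed, is $k^{-\omega(k)}$.
\end{lemma}

\begin{proof}
For a set $R$ of slots, let $\cE_R$ be the event that, after the edges corresponding to $R$ are deleted from $A$ and $B$, both graphs are typical and every slot of $R$ is lightly closed. This event is independent of which slots of $R$ are filled.

Suppose that the event in the lemma holds. Each of the $\lambda$ slots is joined to a witness by at most two edges, and these differ from the edge of the slot itself. Select each of the slots with probability $1/2$, and keep a selected slot if neither of its witnessing edges belongs to a selected slot. Each slot is kept with probability at least $1/8$, and deleting edges creates no hubs. Hence there is a set $R$ of $j = \lfloor\lambda/8\rfloor$ filled slots for which $\cE_R$ holds.

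The probability in question is therefore at most
$$\sum_{|R| = j}q^j\,\Pr(\cE_R) = \bigg(\frac{q}{1-q}\bigg)^j\sum_{|R| = j}\Pr\big(\cE_R \text{ holds and no slot of $R$ is filled}\big).$$
If the last event holds, then $A$ and $B$ are themselves typical, and $R$ consists of lightly closed slots. By Lemma~\ref{lem:light}, the right-hand side is at most
$$(2q)^j\binom{O(k^2/t)}{j} \le \bigg(\frac{O(k)}{j}\bigg)^j = \exp\big(-\Omega(\lambda\log\log k)\big) = k^{-\omega(k)},$$
as claimed.
\end{proof}

\section{Proof of Theorem~\ref{thm:graph}}\label{sec:final}

Sequences with many repeated coordinates are rare, while those with few have many slots. We now balance these two effects. Write $\rho_0k$, $\rho_Ak$, $\rho_Bk$ and $\rho_2k$ for the sizes of $I_0$, $I_A$, $I_B$ and $I_2$, and define the \emph{cost} of $x$ to be
$$c(x) = \rho_A + \rho_B + 2\rho_2 = 1 - \rho_0 + \rho_2.$$

\begin{lemma}\label{lem:prob}
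For each fixed $x$, the probability that $A$ and $B$ are typical and $x$ is independent is at most $k^{-(1-c(x)-o(1))k}$. The probability that in addition $x$ is scattered is at most $k^{-(1+\eps^3/4-c(x)-o(1))k}$.
\end{lemma}

\begin{proof}
Given sets $Z_A,Z_B \subset [m]$ of size less than $2t^2$, reveal the edges of $A$ that meet $Z_A$ and the edges of $B$ that meet $Z_B$. Call a slot \emph{free} if its edge has not been revealed, and it lies in no set $J_A(z)$ with $z \in Z_A$ and in no set $J_B(z)$ with $z \in Z_B$. The revealed edges determine the number $F$ of free slots, and given these edges the number of filled free slots is $\operatorname{Bin}(F,q)$. By Markov's inequality, with $y = 1/\log\log k$,
\begin{equation}\label{eq:binomial}
\Pr\big(\operatorname{Bin}(F,q) \le \lambda\big) \le y^{-\lambda}e^{-(1-y)qF} = k^{o(k)}e^{-(1-o(1))qF}.
\end{equation}

We next bound $F$ from below when $A$ and $B$ are typical, and $Z_A$ and $Z_B$ are their sets of hubs. Define
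$$\sigma_A = \frac1k\min_{b \in [m]}|I_A \setminus J_B(b)| \qquad\text{and}\qquad \sigma_B = \frac1k\min_{a \in [m]}|I_B \setminus J_A(a)|.$$
To count free $A$-slots, discard each $i \in I_0 \cup I_A$ such that $a_i \in Z_A$, or $i \in J_A(z)$ for some $z \in Z_A$. Discard also the indices of $I_0$ that lie in one of the sets $J_B(z)$ with $z \in Z_B$, and the indices of $I_A$ that lie in two of them. By Lemma~\ref{lem:hubs}, we have discarded $o(k)$ indices. Every remaining pair that meets $I_0$ is a free slot, and each remaining index of $I_A$ forms a free slot with at least $\sigma_Ak - o(k)$ others in $I_A$. Since $\rho_A \ge \sigma_A$, there are at least $\big(\rho_0^2/2 + \rho_0\rho_A + \sigma_A^2/2 - o(1)\big)k^2$ free $A$-slots. Adding the corresponding bound for $B$ gives
$$F \ge \bigg(\rho_0(1-\rho_2) + \frac{\sigma_A^2+\sigma_B^2}{2} - o(1)\bigg)k^2.$$
Recalling that $qk = (1+\eps)\log k$, $\rho_0+\rho_2 \le 1$ and $\eps < 1/2$, we deduce that
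\begin{align*}
c(x) + \frac{qF}{k\log k} &\ge 1 + \rho_2(1-\rho_0) + \eps\rho_0(1-\rho_2) + \frac{\sigma_A^2+\sigma_B^2}{2} - o(1)\\
&\ge 1 + \frac{\eps}{4}\big(\rho_0+\rho_2+\sigma_A+\sigma_B\big)^2 - o(1).
\end{align*}
Some member of $\cC$ contains at least $(\rho_A-\sigma_A+\rho_B-\sigma_B)k$ terms of $x$. So if $x$ is scattered, then $\rho_0+\rho_2+\sigma_A+\sigma_B > \eps$. Taking $\eta = 0$ for the first claim and $\eta = \eps^3/4$ for the second, we have shown that
\begin{equation}\label{eq:F}
qF \ge \big(1+\eta-c(x)-o(1)\big)k\log k.
\end{equation}

If $x$ is independent, then the pair $x_i,x_j$ is closed for every filled slot $\{i,j\}$. When the slot is free, the pair is not closed by a hub, and so the slot is lightly closed. Hence, unless the event of Lemma~\ref{lem:filled} occurs, there is a choice of $(Z_A,Z_B)$ for which~\eqref{eq:F} holds and fewer than $\lambda$ free slots are filled. There are $k^{o(k)}$ choices of $(Z_A,Z_B)$, so both claims follow from~\eqref{eq:binomial} and Lemma~\ref{lem:filled}.
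\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $x$ be uniformly random, and independent of $A$ and $B$. We first bound the probability that it produces a given partition $(I_0,I_A,I_B,I_2)$, whose cost we denote by $c$. Each coordinate has at most $t^7$ popular values, and these can be chosen in $k^{o(k)}$ ways. Fix them, and reveal the terms of $x$ in order. An index in $I_A \cup I_B$ must repeat an earlier value in a specified coordinate, which has conditional probability at most $k/m$. For an index in $I_2$ the probability is at most $2t^7/m + (k/m)^2 \le 2(k/m)^2$. Since $c \le 2$, the partition has probability at most
$$k^{o(k)}(k/m)^{ck} \le k^{-(c-2\gamma-o(1))k}.$$

Now apply Lemma~\ref{lem:prob} and sum over the $4^k$ partitions. The probability that $A$ and $B$ are typical and $x$ is independent is at most $k^{-(1-2\gamma-o(1))k}$, and the probability that in addition $x$ is scattered is at most $k^{-(1+\eps^3/4-2\gamma-o(1))k}$. By Markov's inequality and Lemma~\ref{lem:typical}, there are typical graphs $A$ and $B$ for which both bounds in the theorem hold.
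\end{proof}

\end{document}
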